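\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rmk}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lemma}[Def]{Lemma}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HHH}{\mathfrak{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}

\title{H\"ormander's theorem for chaos-driven stochastic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
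\maketitle

\begin{abstract}
We prove H\"ormander's theorem for Young and rough differential equations driven by locally non-deterministic processes in a finite sum of Wiener chaoses. This class contains the Hermite processes of every order and every self-similarity parameter. The law of the solution has a smooth density on the open set where the bracket condition holds, and it is absolutely continuous on the whole space if that set contains the initial point. Neither ellipticity, nor independence of the components of the noise, nor a growth condition on the coefficients is required. The localisation is necessary: for every non-Gaussian Hermite process, and in contrast with fractional Brownian motion, the bracket condition at the initial point does not give a globally smooth density. The solution may also fail to belong to any space $\D^{1,p}$ with $p>1$. We therefore apply Malliavin calculus to its Taylor polynomials on a short final time interval.
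\end{abstract}

\section{Introduction}

We study the law of the solution to
\begin{equation}\label{eq:sde}
X_t=x_0+\int_0^tV_0(X_s)\,ds+\sum_{\ell=1}^m\int_0^tV_\ell(X_s)\,dF^\ell_s,\qquad t\in[0,T],
\end{equation}
where:
\begin{itemize}
\item $x_0\in\R^d$, and $V_0,\dots,V_m$ are vector fields on $\R^d$, of class $C^\infty$ unless otherwise stated;
\item $F$ is an $\R^m$-valued process in a finite sum of Wiener chaoses, with regularity index $H\in(0,1)$, the main example being a Hermite process;
\item the integrals are Young integrals if $H>1/2$, and rough integrals otherwise.
\end{itemize}
We write $\U$ for the open set on which H\"ormander's condition holds. Thus $x\in\U$ if $\R^d$ is spanned by the values at $x$ of $V_1,\dots,V_m$ and of their iterated brackets with $V_0,\dots,V_m$.

For Gaussian noise, and coefficients bounded with all their derivatives, the question is well understood. Malliavin \cite{Mal} introduced his calculus to treat Brownian motion. For fractional Brownian motion with $H>1/2$, Nualart and Saussereau \cite{NS} obtained a density in the elliptic case, and Baudoin and Hairer \cite{BH} proved that $X_t$ has a smooth density whenever $x_0\in\U$. Gaussian rough paths were treated in \cite{CF,HP,CHLT}. The smoothness results rely on the Jacobian of the flow having moments of all orders, see \cite{CLL}.

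Much less is known in higher chaoses. Yang \cite{Yang} proved absolute continuity for elliptic Young equations, under a non-determinism assumption on the kernels. The work closest to ours is that of Loosveldt, Nachit and Nourdin \cite{LNN}. Their Theorem 5.2 gives absolute continuity when $H>1/2$, the coefficients are $C^3_b$ and elliptic at every point, and the noise satisfies an independence and a non-degeneracy condition, which they verify for Hermite processes. A scalar equation of Cox--Ingersoll--Ross type is studied in \cite{Lec}. As for smoothness, Moldavskaya \cite{Mol}, extending earlier results for orders two and three, obtained Schwartz densities for Hermite processes and for their integrals against deterministic functions. We know of no earlier theorem giving smooth densities, or allowing a bracket condition, for general equations \eqref{eq:sde} driven by a non-Gaussian Hermite process.

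We establish both, under a regularity hypothesis $\mathbf{(A_1)}$ and a local non-determinism hypothesis $\mathbf{(A_2)}$, stated in Subsection \ref{sub:hyp}. For every $t\in(0,T]$:
\begin{enumerate}
\item the law of $X_t$ has a $C^\infty$ density on $\U$, whatever $x_0$ is. This density is a Schwartz function if the coefficients are $C_b^\infty$ and the bracket condition is uniform (Theorem \ref{thm:smooth});
\item the law of $X_t$ is absolutely continuous on $\R^d$ if $x_0\in\U$ (Theorem \ref{thm:ac}). When $H>1/2$ and brackets of length at most $r$ suffice, $C^{r+2}$ coefficients are enough (Theorem \ref{thm:finite}).
\end{enumerate}
All Hermite processes satisfy both hypotheses. For them, the case $r=1$ already contains the density result of \cite{LNN}, with ellipticity at the single point $x_0$. For a general noise, $\mathbf{(A_2)}$ does not follow from the assumptions of \cite{LNN}. Some change is unavoidable, since both conclusions are false under those assumptions (Appendix \ref{app}).

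One would like to merge the two conclusions into the statement of \cite{BH}, namely that $x_0\in\U$ gives a smooth density on all of $\R^d$. We show that this is false for every Hermite process of order $q\ge2$ (Proposition \ref{prop:notsmooth}).

The main obstacle is a lack of integrability. For $dX=\sin(X)\,dF$ and $x_0=0$, the Jacobian is $e^{F_t}$, whereas a variable of the $q$th chaos has tails of order $\exp(-cz^{2/q})$. In fact $X_t$ need not belong to $\D^{1,p}$ (Proposition \ref{prop:notsobolev}), so the usual smoothness criterion cannot be applied. Our proof of smoothness never differentiates the solution.

Section \ref{sec:back} presents the setting and the strategy, and Section \ref{sec:tools} contains the estimates on polynomials. Smoothness is proved in Section \ref{sec:smooth} and absolute continuity in Section \ref{sec:ac}. Section \ref{sec:hermite} deals with Hermite processes.

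The letters $I$ and $J$ denote compact subintervals of $[0,T]$ of positive length. For $I=[s,t]$ we write $|I|=t-s$ and $F_I=F_t-F_s$, and we use the subscripts $I$ and $s,t$ interchangeably. Events $E_\eps$ hold \emph{with overwhelming probability} (w.o.p.) if $\P(E_\eps^c)=O(\eps^k)$ for every $k$ as $\eps\to0$. The class $C_b^\infty$ consists of the functions that are bounded together with all their derivatives.

\section{Background and strategy}\label{sec:back}

\subsection{Polynomials on a Wiener space}

Let $(\Omega,\mathcal F,\P,\HHH)$ be an abstract Wiener space with isonormal process $W$. We denote by $D$ the Malliavin derivative, by $D^*$ its adjoint, by $\|\cdot\|_{k,p}$ the norm of $\D^{k,p}$, and by $I_q$ the multiple integrals; see \cite{Nua}. For $Q\ge1$, let $\PP_Q$ be the sum of the chaoses of orders $0,\dots,Q$.

\paragraph{Moments and small balls.}
The space $\PP_Q$ is closed under convergence in probability. On it, each norm $\|\cdot\|_{k,p}$ is equivalent to the $L^2$ norm, with constants depending only on $Q,k,p$ (see \cite[Chapters 5 and 6]{Jan} and \cite[Chapter 1]{Nua}). The inequality of Carbery and Wright \cite{CW} states that
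\begin{equation}\label{eq:cw}
\P(|G|\le x)\le C_Q\big(x/\|G\|_{L^2}\big)^{1/Q},\qquad x>0,\quad G\in\PP_Q\setminus\{0\}.
\end{equation}
It is proved for finitely many Gaussian variables with a dimension-free constant, and extends to $\PP_Q$ by approximation.

\paragraph{Conditioning.}
Let $\Pi$ be the orthogonal projection onto a closed subspace $\mathfrak K\subset\HHH$, and let $\G$ be the completed $\sigma$-algebra generated by $\{W(h):h\perp\mathfrak K\}$. The restrictions of $W$ to $\mathfrak K$ and to $\mathfrak K^\perp$ are independent. If the second one is frozen, then $G\in\PP_Q$ almost surely becomes an element of the space $\PP_Q$ built on $\mathfrak K$, with derivative $\Pi DG$. This is clear for cylindrical polynomials, and follows in general by approximation and Fubini's theorem. The preceding estimates therefore hold conditionally on $\G$, and so does the Poincar\'e inequality:
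\begin{equation}\label{eq:poincare}
\Var(G\mid\G)\le\E\big[\|\Pi DG\|^2\mid\G\big].
\end{equation}
The chaos expansion also shows that $G$ is $\G$-measurable if and only if $\Pi DG=0$, and that $DG$ is then $\G$-measurable.

\subsection{The hypotheses and the solution}\label{sub:hyp}

Fix $H\in(0,1)$, put $n=\lfloor1/H\rfloor$, and assume $F_0=0$. We use words $w$ in the letters $0,\dots,m$, the letter $0$ standing for time. The length of $w$ is $|w|$, and $\mathcal W$ is the set of non-empty words of length at most $n$ that do not contain $0$. Our reference for rough paths is \cite{FV}.

\begin{quote}
$\mathbf{(A_1)}$ The process $F$ has a weakly geometric rough path lift $\mathbf F=(\mathbf F^w)_{w\in\mathcal W}$, and there are $Q$ and $C$ such that, for all $I$ and $w\in\mathcal W$,
\[\mathbf F^w_I\in\PP_Q\qquad\text{and}\qquad\|\mathbf F_I^w\|_{L^2}\le C|I|^{|w|H}.\]
\end{quote}
If $H>1/2$, then $\mathbf F_I=F_I$ and no lift is involved. For a process in a single chaos, $\mathbf{(A_1)}$ is then hypothesis $\mathbf{(H_2)}$ of \cite{LNN}.

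\begin{quote}
$\mathbf{(A_2)}$ There are $K<2H$, $c>0$ and closed subspaces $\HHH_I\subset\HHH$, increasing with $I$, such that the completed $\sigma$-algebras $\G_I=\sigma(W(h):h\perp\HHH_I)$ satisfy:
\begin{enumerate}[(i)]
\item $\mathbf F_J$ is $\G_I$-measurable whenever $I$ and $J$ have disjoint interiors;
\item $\Var(y\cdot F_I\mid\G_I)\ge c|y|^2|I|^{2K}$ almost surely, for all $I$ and $y\in\R^m$.
\end{enumerate}
\end{quote}
We write $\Pi_I$ for the orthogonal projection onto $\HHH_I$.

\begin{Rmk}
Hypothesis $\mathbf{(A_2)}$ is modelled on Condition 2 of Cass, Hairer, Litterer and Tindel \cite{CHLT}. For a Gaussian process with i.i.d.\ components and its natural lift, one takes for $\HHH_I$ the orthogonal complement of the increments outside $I$, and (ii) becomes that condition with exponent $2K$. In particular, fractional Brownian motion with $H>1/4$ is covered. We need no analogue of the complementary Young regularity or of the non-negative conditional covariance assumed in \cite{CHLT}.
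\end{Rmk}

Both hypotheses are in force until the end of Section \ref{sec:ac}. We fix exponents such that
\[
\frac1{n+1}<\gamma<\gamma'<H,\qquad K<\theta<2\gamma,\qquad\kappa=\min\{\gamma,\ 2\gamma-\theta,\ (n+1)\gamma-1\}>0.
\]
The \emph{weight} $\wt w$ of a word is obtained by counting $1$ for each letter $0$ and $\gamma$ for each other letter.

\paragraph{The signature.}
For $N>n$, let $\mathcal T_N$ be the tensor algebra over $\R^{1+m}$ truncated at level $N$, with basis $(e_w)_{|w|\le N}$. Let $S_I=\sum_wS_I^we_w$ be the signature of the pair formed by time and $\mathbf F$ \cite[Sections 9.1 and 9.4]{FV}. Thus $S_I^\emptyset=1$, $S_I^0=|I|$, and $S^w=\mathbf F^w$ for $w\in\mathcal W$. Every other word has weight at least $1+\kappa$, and for such a word
\begin{equation}\label{eq:sewing}
S^w_{s,t}=\lim\sum_{[u,v]}\ \sum_{\substack{w=w'w''\\ w',w''\ne\emptyset}}S^{w'}_{s,u}S^{w''}_{u,v}
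\end{equation}
along partitions of $[s,t]$ with vanishing mesh. Chen's relation $S_{s,t}=S_{s,u}S_{u,t}$ holds, and $S_I$ is the exponential of a Lie element.

For $w=w_1\cdots w_k$ and $a\in\mathcal T_N$, put $\ad_wa=[e_{w_1},[\dots,[e_{w_k},a]]]$. The algebra morphism $e_w\mapsto\ad_w$ sends a Lie element $b$ to $[b,\cdot\,]$. It therefore sends $e^b$ to conjugation by $e^b$, and so
\begin{equation}\label{eq:Ad}
S_I\,a\,S_I^{-1}=\sum_{|w|\le N}S_I^w\ad_wa.
\end{equation}

\begin{Lemma}\label{lem:sig}
Let $|w|\le N$.
\begin{enumerate}[(a)]
\item We have $S_I^w\in\PP_{NQ}$ and $\|S_I^w\|_{L^p}\le C_p|I|^{\wt w}$ for all $p<\infty$. If $I$ and $J$ have disjoint interiors, $S_J$ is $\G_I$-measurable.
\item W.o.p., $|S_I^w|\le|I|^{\wt w}$ simultaneously for all $I$ with $|I|\le\eps$.
\item For a given $I$ of length $\eps$, we have $\|DS_I^w\|\le\eps^{\wt w}$ w.o.p., uniformly in $I$.
\end{enumerate}
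\end{Lemma}

\begin{proof}
By the equivalence of moments and Kolmogorov's criterion \cite[Appendix A]{FV}, the variable $R=\max_{w\in\mathcal W}\sup_I|\mathbf F_I^w|/|I|^{\gamma'|w|}$ has moments of all orders. An induction on $|w|$ in \eqref{eq:sewing} gives $S_I^w\in\PP_{|w|Q}$ and the measurability statement. By the sewing lemma, it also gives
\[|S_I^w|\le C(1+R)^{|w|}|I|^{\wt w'},\]
where $\wt w'$ is the weight computed with $\gamma'$. Hence $\|S_I^w\|_{1,p}\le C_p|I|^{\wt w'}$. If $w$ contains only zeros, then $S_I^w=|I|^{|w|}/|w|!$ and (b), (c) are trivial. Otherwise $\wt w'\ge\wt w+\gamma'-\gamma$, and they follow from Markov's inequality.
\end{proof}

\paragraph{The solution.}
We recall the following facts from \cite[Chapters 10 and 11]{FV}. Equation \eqref{eq:sde} has a unique solution up to an explosion time $\zeta$, with $\zeta=\infty$ if there is no explosion. By the law of $X_t$ we mean the measure
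\[\mu_t=\P(t<\zeta,\ X_t\in\cdot\,).\]
The flow $\Phi_{u,t}$ depends measurably on $(\mathbf F_J)_{J\subset[u,t]}$, and is a diffeomorphism from its open domain onto its image.

Regard vector fields as differential operators, put $V_w=V_{w_1}\cdots V_{w_k}$, and extend $e_w\mapsto V_w$ to a linear map $a\mapsto V_a$. If the $V_i$ are $C_b^\infty$, there is no explosion and $|X_t-x_0|$ is bounded by a polynomial in $R$. In that case, on the event of Lemma \ref{lem:sig}(b), every solution satisfies the Euler estimate \cite[Chapter 10]{FV}
\begin{equation}\label{eq:euler}
\Big|X_v-X_u-\sum_{1\le|w|\le N}(V_w\id)(X_u)\,S^w_{u,v}\Big|\le C(v-u)^{N\gamma},\qquad0\le v-u\le\eps\le1,
\end{equation}
with a deterministic constant $C$. In particular $|X_v-X_u|\le C\eps^\gamma$.

Finally, let
\[\B_r=\{\ad_we_\ell:\ |w|<r,\ 1\le\ell\le m\}.\]
For $N\ge r$ and $a\in\B_r$, the operator $V_a$ is the corresponding bracket of vector fields, and $(V_a\id)(x)=V_a(x)$. Thus $x\in\U$ if and only if $\{V_a(x):a\in\B_r\}$ spans $\R^d$ for some $r$.

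\subsection{Roadmap}

To estimate the Fourier transform of $\mu_t$ at $\xi$, we condition on $\G_I$, where $I=[t-\eps,t]$ and $\eps$ is a small negative power of $|\xi|$. We then replace $X_t$ by its Taylor polynomial \eqref{eq:euler}, at a cost of $|\xi|\eps^{N\gamma}$. The central step is Proposition \ref{prop:key}: w.o.p., the gradient of this polynomial is larger than $\eps^\nu$, with an exponent $\nu$ that \emph{does not depend on $N$}. We can therefore choose $\eps$ first and $N$ afterwards.

Several of the ingredients are borrowed. Estimating the Fourier transform through a short final interval is an idea used for diffusions by Fournier and Printems \cite{FP} and De Marco \cite{DM}. Deriving non-degeneracy from the stochastic Taylor expansion goes back to Kusuoka and Stroock \cite{KS}; see \cite{GW} for fractional Brownian motion. The induction on brackets adapts the H\"older roughness and the deterministic Norris lemma of Hairer and Pillai \cite{HP}, see also \cite{CHLT}. Here it takes place inside $\mathcal T_N$, and it is started by a roughness property of $DF$.

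\section{Tools for Wiener polynomials}\label{sec:tools}

\subsection{Roughness of the noise and of its derivative}

\begin{Def}\label{def:rough}
Fix $N>n$. Let $J$ have length $\delta<1$, and divide it into $L=\lceil\log(1/\delta)\rceil$ equal intervals $J_1,\dots,J_L$. We call $J$ \emph{rough} if:
\begin{enumerate}[(a)]
\item $|S^w_{J_j}|\le\delta^{\wt w}$ and $\|DS^w_{J_j}\|\le\delta^{\wt w}$ for all $j$ and all $|w|\le N$;
\item $\max_j|y\cdot F_{J_j}+z|\ge|y|\delta^\theta$ for all $y\in\R^m$ and $z\in\R$;
\item $\max_j\|\Pi_{J_j}D(y\cdot F_{J_j})\|\ge|y|\delta^\theta$ for all $y\in\R^m$.
\end{enumerate}
\end{Def}

\begin{Lemma}\label{lem:rough}
An interval of length $\delta$ is rough w.o.p.\ as $\delta\to0$, uniformly in its position.
\end{Lemma}

\begin{proof}
Property (a) follows from Lemma \ref{lem:sig}. Fix a unit vector $y$ and $z\in\R$, and put
\[E_j=\{|y\cdot F_{J_j}+z|\le3\delta^\theta\},\qquad E_j'=\{\|\Pi_{J_j}D(y\cdot F_{J_j})\|^2\le9\delta^{2\theta}\}.\]
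Conditionally on $\G_{J_j}$, the variable $y\cdot F_{J_j}+z\in\PP_Q$ has second moment at least $c(\delta/L)^{2K}$. By \eqref{eq:poincare}, the variable $\|\Pi_{J_j}D(y\cdot F_{J_j})\|^2\in\PP_{2Q}$ has conditional mean at least $c(\delta/L)^{2K}$. With $\rho=(\theta-K)/(2Q)$, inequality \eqref{eq:cw} gives, for small $\delta$,
\[\P(E_j\mid\G_{J_j})+\P(E_j'\mid\G_{J_j})\le C\big(L^K\delta^{\theta-K}\big)^{1/Q}\le\delta^\rho.\]
For $i\ne j$, both $F_{J_i}$ and $DF_{J_i}$ are $\G_{J_j}$-measurable, so $E_i,E_i'\in\G_{J_j}$. Conditioning successively, we find that $\bigcap_jE_j$ and $\bigcap_jE_j'$ each have probability at most $\delta^{\rho L}$.

Now assume (a), with $\delta$ small. The maps $y\mapsto y\cdot F_{J_j}$ and $y\mapsto D(y\cdot F_{J_j})$ then have norm at most $1$. If (b) fails for a unit vector $y$ and some $z$, then $|z|\le2$, and $\bigcap_jE_j$ occurs for some point of a fixed $\delta^\theta$-net of $\{|y|=1\}\times[-2,2]$. In the same way, if (c) fails, then $\bigcap_jE_j'$ occurs for some point of the net. The net can be taken with $O(\delta^{-m\theta})$ points. These failures thus have probability $O(\delta^{\rho L-m\theta})$, which suffices because $L\to\infty$.
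\end{proof}

\subsection{Non-degeneracy of Taylor polynomials}

For a linear form $\lambda$ on $\mathcal T_N$, we write $D\lambda(S_I)=\sum_w\lambda(e_w)DS_I^w$.

\begin{Prop}\label{prop:key}
For every $r\ge1$ there is $\nu>0$ with the following property. Let $N>\max(r,n)$ and $M\ge1$, and let $I$ have length $\eps$. Then, w.o.p.\ and uniformly in $I$, the inequality
\[\|\Pi_ID\lambda(S_I)\|>\eps^\nu\]
holds simultaneously for all linear forms $\lambda$ on $\mathcal T_N$ such that
\begin{equation}\label{eq:lambda}
\max_{|w|\le N}|\lambda(e_w)|\le M\qquad\text{and}\qquad\max_{a\in\B_r}|\lambda(a)|\ge1/M.
\end{equation}
\end{Prop}

\begin{proof}
Put
\[k_0=r(n+1),\quad\alpha=\frac{\kappa}{2+\kappa},\quad\nu=\alpha^{-k_0},\quad\eps_k=\eps^{\nu\alpha^k},\quad\delta_k=\eps_k^{1/\kappa}.\]
Then $\eps_0=\eps^\nu$ and $\eps_{k_0}=\eps$. For $\eps<1$ and $1\le k\le k_0$, we have $\delta_k\le\eps$ and
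\begin{equation}\label{eq:scales}
\delta_k^{-2}\eps_{k-1}=\delta_k^\kappa=\eps_k.
\end{equation}
For each such $k$, cover $I=[s,t]$ by $\lceil\eps/\delta_k\rceil$ subintervals of length $\delta_k$. Their total number is polynomial in $1/\eps$. Hence, w.o.p., all of them are rough and the bounds of Lemma \ref{lem:sig}(b) hold. We work on this event. The constants below are deterministic. They may depend on $N$ and $M$, but not on $I$ or $\lambda$.

Let $\lambda$ satisfy \eqref{eq:lambda}, put $\Lambda=\|\Pi_ID\lambda(S_I)\|$, and define
\[Y^a_u=\lambda(S_{s,u}\,a\,S_{u,t}),\qquad\|Y^a\|=\sup_{u\in I}|Y_u^a|.\]
Only finitely many $a\in\mathcal T_N$ will be used. By Chen's relation, the maps $u\mapsto S_{s,u}$, $u\mapsto S_{u,t}$ and $Y^a$ are bounded by $C$ and are $\gamma$-H\"older with constant $C$. Moreover, \eqref{eq:Ad} gives
\begin{equation}\label{eq:incr}
Y_v^a-Y_u^a=\sum_{1\le|w|\le N}S^w_{u,v}\,Y_u^{\ad_wa},\qquad s\le u\le v\le t.
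\end{equation}
In the first three steps, $\delta$ is any of the $\delta_k$, the time $\tau\in I$ is arbitrary, and $J$ is an interval of the corresponding cover that contains $\tau$.

\emph{Step 1: the noise directions.}
Let $J_j=[u,v]$, and differentiate $S_I=S_{s,u}S_{u,v}S_{v,t}$. The two outer factors are $\G_{J_j}$-measurable, so
\[\Pi_{J_j}D\lambda(S_I)=\sum_w\lambda(S_{s,u}\,e_w\,S_{v,t})\,\Pi_{J_j}DS^w_{J_j}.\]
The left-hand side has norm at most $\Lambda$, since $\HHH_{J_j}\subset\HHH_I$. On the right, the words $\emptyset$ and $0$ contribute nothing, and the words of length at least two contribute $O(\delta^{2\gamma})$. For a letter $\ell\ge1$, the coefficient is $Y_\tau^{e_\ell}+O(\delta^\gamma)$, and $\|DF^\ell_{J_j}\|\le\delta^\gamma$. Therefore
\[\Big\|\sum_{\ell=1}^mY_\tau^{e_\ell}\,\Pi_{J_j}DF^\ell_{J_j}\Big\|\le\Lambda+C\delta^{2\gamma}\qquad\text{for every }j.\]
We apply Definition \ref{def:rough}(c). Since $\theta<2$ and $2\gamma-\theta\ge\kappa$, we obtain
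\begin{equation}\label{eq:step1}
\|Y^{e_\ell}\|\le C(\delta^{-2}\Lambda+\delta^\kappa),\qquad1\le\ell\le m.
\end{equation}

\emph{Step 2: brackets with the noise.}
Formula \eqref{eq:incr} on $J_j$ gives
\[\Big|\sum_{\ell=1}^mY_\tau^{[e_\ell,a]}F^\ell_{J_j}+\frac\delta L\,Y_\tau^{[e_0,a]}\Big|\le2\|Y^a\|+C\delta^{2\gamma}.\]
The second term on the left does not depend on $j$. By Definition \ref{def:rough}(b),
\begin{equation}\label{eq:step2}
\|Y^{[e_\ell,a]}\|\le C(\delta^{-2}\|Y^a\|+\delta^\kappa),\qquad1\le\ell\le m.
\end{equation}

\emph{Step 3: brackets with the drift.}
Apply \eqref{eq:incr} on $J$ itself. The word $0$ contributes $\delta Y_\tau^{[e_0,a]}+O(\delta^{1+\gamma})$, and the words outside $\mathcal W\cup\{0\}$ contribute $O(\delta^{1+\kappa})$. Dividing by $\delta$, we get
\begin{equation}\label{eq:step3}
\|Y^{[e_0,a]}\|\le C\Big(\delta^{-2}\max_{w\in\mathcal W\cup\{\emptyset\}}\|Y^{\ad_wa}\|+\delta^\kappa\Big).
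\end{equation}

\emph{Step 4: induction.}
For $\ell\ge1$, define the rank of the expression $\ad_we_\ell$ as $1+|w|+n|w|_0$, where $|w|_0$ is the number of zeros in $w$. Suppose that $\Lambda\le\eps_0$. We claim that, for $1\le k\le k_0$,
\[\|Y^b\|\le C\eps_k\qquad\text{for every $b$ of rank at most $k$.}\]
For $k=1$, use \eqref{eq:step1} with $\delta=\delta_1$, and \eqref{eq:scales}. As $\eps_k$ increases with $k$, it remains to treat an element $b$ of rank exactly $k\ge2$. If $b=[e_\ell,a]$ with $\ell\ge1$, then $a$ has rank $k-1$. If $b=[e_0,a]$, then $a$ has rank $k-n-1$, so every $\ad_wa$ in \eqref{eq:step3} has rank at most $k-1$. In both cases, the claim follows from \eqref{eq:step2} or \eqref{eq:step3} with $\delta=\delta_k$, and from \eqref{eq:scales}.

Every $a\in\B_r$ has rank at most $k_0$, so $|Y_s^a|\le C\eps$. On the other hand, $Y_s^a=\lambda(aS_I)=\lambda(a)+O(\eps^\gamma)$. This contradicts \eqref{eq:lambda} once $\eps$ is below a deterministic threshold. Hence $\Lambda>\eps^\nu$.
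\end{proof}

\subsection{A localised integration by parts}

The next estimate is of a standard type. We prove it because we need the power of $\tau$ to be independent of the degree.

\begin{Lemma}\label{lem:ibp}
Let $P\in(\PP_{Q'})^d$ satisfy $\E|P-\E P|^2\le1$, and let $\varphi\in C_b^\infty(\R^d)$. For $\xi\ne0$, put $G=\xi\cdot P/|\xi|$. Then, for all $\tau\in(0,1]$ and $k\ge1$,
\[\big|\E[\varphi(P)e^{i\xi\cdot P}]\big|\le\|\varphi\|_\infty\,\P(\|DG\|\le\tau)+C(|\xi|\tau^4)^{-k},\]
where $C$ depends only on $k,Q',d$ and $\varphi$.
\end{Lemma}

\begin{proof}
Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. The function $\psi(x)=\chi(2x)/x$ belongs to $C_b^\infty$. Put $\Gamma=\tau^{-2}\|DG\|^2$ and
\[v=\tau^{-2}\psi(\Gamma)DG,\qquad U_0=\varphi(P)\chi(\Gamma),\qquad U_{k+1}=D^*(U_kv)=U_kD^*v-\langle DU_k,v\rangle.\]
Replacing $\varphi(P)$ by $U_0$ costs at most the first term of the bound. By the locality of $D$, every $U_k$ vanishes on $\{\Gamma<1/2\}$, and outside this event $\langle DG,v\rangle=1$. Duality thus gives
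\[\E[U_{k+1}e^{i|\xi|G}]=i|\xi|\,\E[U_ke^{i|\xi|G}],\]
so that $|\E[U_0e^{i|\xi|G}]|\le|\xi|^{-k}\E|U_k|$.

Each Sobolev norm of $DP$ is bounded by a constant. Hence $\|U_0\|_{j,p}\le C\tau^{-2j}$ and $\|v\|_{j,p}\le C\tau^{-2j-2}$. For $p>1$, the continuity of $D^*$ from $\D^{j+1,p}(\HHH)$ to $\D^{j,p}$ and the Leibniz rule give
\[\|U_{k+1}\|_{j,p}\le C\sum_{i=0}^{j+1}\|U_k\|_{i,2p}\|v\|_{j+1-i,2p}.\]
By induction on $k$, we get $\|U_k\|_{j,p}\le C\tau^{-2j-4k}$. The case $j=0$ ends the proof.
\end{proof}

\section{Smoothness of the density}\label{sec:smooth}

We say that the vector fields are \emph{uniformly hypoelliptic} if they are $C_b^\infty$ and if, for some $r$,
\begin{equation}\label{eq:unif}
\inf_{x\in\R^d}\ \inf_{|\eta|=1}\ \max_{a\in\B_r}|\eta\cdot V_a(x)|>0.
\end{equation}

\begin{Thm}\label{thm:smooth}
Assume $\mathbf{(A_1)}$ and $\mathbf{(A_2)}$, and let $x_0\in\R^d$ and $t\in(0,T]$.
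\begin{enumerate}[(a)]
\item The restriction of $\mu_t$ to $\U$ has a density $p_t\in C^\infty(\U)$. For each compact set $A\subset\U$, there are $\nu'$ and $C_0,C_1,\dots$, independent of $t$ and $x_0$, such that
\[\sup_A|\nabla^jp_t|\le C_j\,t^{-\nu'(d+j)},\qquad j\ge0.\]
\item If the vector fields are uniformly hypoelliptic, these bounds hold with $A=\R^d$, and $p_t$ is a Schwartz function.
\end{enumerate}
\end{Thm}

We deduce the theorem from a Fourier estimate. Its conditional form will be used in Section \ref{sec:ac}.

\begin{Prop}\label{prop:fourier}
Let $\varphi\in C_c^\infty(\U)$. There is $\nu>0$ such that, for all $k\ge1$, $t\in(0,T]$ and $|\xi|\ge t^{-8\nu}$,
\begin{equation}\label{eq:fourier}
\E\Big|\E\big[\mathbf 1_{\{t<\zeta\}}\varphi(X_t)e^{i\xi\cdot X_t}\mid\G_{[0,t]}\big]\Big|\le C_k|\xi|^{-k},
\end{equation}
with $C_k$ independent of $t$ and $x_0$. In the uniformly hypoelliptic case, the same holds for $\varphi=1$.
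\end{Prop}

\begin{proof}
Let $A_\rho$ be the closed $\rho$-neighbourhood of the support $A$ of $\varphi$, and fix $\rho>0$ with $A_\rho\subset\U$. By compactness, there is $r$ such that \eqref{eq:unif} holds with $x$ restricted to $A_\rho$. Let $\nu$ be given by Proposition \ref{prop:key}. Put
\[\eps=|\xi|^{-1/(8\nu)}\le t,\qquad s=t-\eps,\qquad I=[s,t],\]
and choose $N>\max(r,n)$ with $N\gamma\ge8\nu(k+1)$. We may assume that $|\xi|$ is large. Since $\G_{[0,t]}\subset\G_I$, it suffices to prove \eqref{eq:fourier} with $\G_I$ in place of $\G_{[0,t]}$.

Let $B=\{s<\zeta,\ X_s\in A_\rho\}$. Both $B$ and $\mathbf 1_BX_s$ are $\G_I$-measurable. On $B$, define
\[P=X_s+\sum_{1\le|w|\le N}(V_w\id)(X_s)\,S_I^w.\]

\emph{Step 1: replacing $X_t$ by $P$.}
Choose compactly supported smooth vector fields that agree with the $V_i$ near $A_{2\rho}$. On the event of Lemma \ref{lem:sig}(b), a solution of the modified equation moves by at most $C\eps^\gamma<\rho$ over any subinterval of $I$. This has two consequences. First, if $B$ occurs, then $t<\zeta$ and $X$ solves the modified equation on $I$. Second, if $t<\zeta$ and $X_t\in A$, then $B$ occurs. Indeed, $X$ would otherwise move by at least $\rho$ after the last time in $I$ at which it is at distance $\rho$ from $A$, while solving the modified equation. By \eqref{eq:euler} we thus have, w.o.p.,
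\[\big|\mathbf 1_{\{t<\zeta\}}\varphi(X_t)e^{i\xi\cdot X_t}-\mathbf 1_B\varphi(P)e^{i\xi\cdot P}\big|\le C|\xi|\eps^{N\gamma}\le C|\xi|^{-k}.\]
The left-hand side is bounded, so its expectation is $O(|\xi|^{-k})$.

\emph{Step 2: oscillation of $P$.}
Let $\eta=\xi/|\xi|$. On $B$, define $\lambda(e_\emptyset)=0$ and $\lambda(e_w)=\eta\cdot(V_w\id)(X_s)$ for $w\neq\emptyset$. This form is $\G_I$-measurable, and
\[\eta\cdot P=\eta\cdot X_s+\lambda(S_I),\qquad\lambda(a)=\eta\cdot V_a(X_s)\quad\text{for }a\in\B_r.\]
In particular, $\lambda$ satisfies \eqref{eq:lambda} with a deterministic $M$. Let $B'\in\G_I$ be the part of $B$ on which $\E[|P-X_s|^2\mid\G_I]>1$. By Lemma \ref{lem:sig}(a) and Markov's inequality, $\P(B')=O(\eps^j)$ for every $j$. On $B\setminus B'$ we apply Lemma \ref{lem:ibp} conditionally on $\G_I$, with $\tau=\eps^\nu$ and with $2k$ in place of $k$. As $|\xi|\tau^4=|\xi|^{1/2}$, this gives
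\[\E\big|\E[\mathbf 1_B\varphi(P)e^{i\xi\cdot P}\mid\G_I]\big|\le C\,\P(B')+C\,\P\big(B\cap\{\|\Pi_ID\lambda(S_I)\|\le\eps^\nu\}\big)+C|\xi|^{-k}.\]
Proposition \ref{prop:key} holds for all admissible forms at once, so the middle term is also $O(\eps^j)$ for every $j$. This proves \eqref{eq:fourier}.

In the uniformly hypoelliptic case, the same proof applies with $B=\Omega$ and without modifying the vector fields.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Take $\varphi\in C_c^\infty(\U)$ equal to $1$ near $A$. We use \eqref{eq:fourier} for $|\xi|\ge t^{-8\nu}$, and the trivial bound otherwise, to get
\[\int_{\R^d}|\xi|^j\,|\widehat{\varphi\mu_t}(\xi)|\,d\xi\le C_j\,t^{-8\nu(d+j)}.\]
Fourier inversion gives (a). With $\varphi=1$, it gives the bounds in (b).

In case (b), $X_t$ has moments of all orders, so all derivatives of $\widehat{\mu_t}$ are bounded. Also, $\widehat{\mu_t}$ decays faster than any power. The interpolation inequality $\|f\|_{C^j}\le C\|f\|_{C^0}^{1/2}\|f\|_{C^{2j}}^{1/2}$ on unit balls shows that its derivatives do too. Hence $\widehat{\mu_t}$ and $p_t$ are Schwartz functions.
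\end{proof}

\section{Absolute continuity on the whole space}\label{sec:ac}

We first show that a singular part of $\mu_t$ can only come from trajectories that never visit $\U$.

\begin{Thm}\label{thm:ac}
Assume $\mathbf{(A_1)}$ and $\mathbf{(A_2)}$. For every $t\in(0,T]$ and every Borel set $\mathcal N\subset\R^d$ of Lebesgue measure zero,
\[\P\big(t<\zeta,\ X_t\in\mathcal N,\ X_u\in\U\text{ for some }u\in[0,t]\big)=0.\]
In particular, $\mu_t$ is absolutely continuous if $x_0\in\U$.
\end{Thm}

\begin{proof}
As $\U$ is open and $X$ is continuous, it is enough to consider one fixed rational $u\in(0,t)$. Let $\pi$ be a regular version of $\P(u<\zeta,\ X_u\in\cdot\mid\G_{[0,u]})$. For $\varphi\in C_c^\infty(\U)$, Proposition \ref{prop:fourier} gives $\E\int|\widehat{\varphi\pi}(\xi)|\,d\xi<\infty$. Using countably many $\varphi$, we see that the restriction of $\pi$ to $\U$ is almost surely absolutely continuous.

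By $\mathbf{(A_2)}$(i), the flow $\Phi_{u,t}$ is $\G_{[0,u]}$-measurable. Consequently,
\[\P(t<\zeta,\ X_u\in\U,\ X_t\in\mathcal N)=\E\big[\pi\big(\U\cap\Phi_{u,t}^{-1}(\mathcal N)\big)\big].\]
The right-hand side vanishes, because the preimage of a null set under a diffeomorphism is null.
\end{proof}

\begin{Rmk}
For real analytic vector fields, the condition $x_0\in\U$ is also necessary, unless $\mu_t=0$. By Nagano's theorem \cite{Nag}, $\R^{1+d}$ is partitioned into integral manifolds of the Lie algebra generated by $\partial_t+V_0,V_1,\dots,V_m$. Solving the equation on these manifolds, forwards and backwards, shows that the one containing $(u,X_u)$ is locally constant in $u$, hence constant. If $x_0\notin\U$, it has dimension at most $d$. Time is a submersion on it, so its section at time $t$ is a null subset of $\R^d$ that carries $\mu_t$.
\end{Rmk}

In the Young regime, finitely many derivatives are enough. The proof combines Lemma \ref{lem:rough} with the classical method of finite-dimensional sections \cite{DLS}. The expansion in its second step is the multidimensional form of the one in \cite[Subsection 3.3]{LNN}.

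\begin{Thm}\label{thm:finite}
Assume $\mathbf{(A_1)}$ with $H>1/2$, and $\mathbf{(A_2)}$. Suppose that $V_0,\dots,V_m$ are of class $C^{r+2}$ and that $\{V_a(x_0):a\in\B_r\}$ spans $\R^d$. Then $\mu_t$ is absolutely continuous for every $t\in(0,T]$.
\end{Thm}

\begin{proof}
By localisation, we may assume that the vector fields have compact support. Here $\gamma>1/2$, and $DF$ has a $\gamma$-H\"older version by Kolmogorov's criterion. The value $X_t$ is a $C^1$ function of the $\gamma$-H\"older driving path. Its derivative is
\[g\mapsto\sum_{\ell=1}^m\int_0^tM_uV_\ell(X_u)\,dg^\ell_u,\qquad M_u=\nabla\Phi_{u,t}(X_u);\]
see \cite[Proposition 4]{NS} and \cite[Section 11.1]{FV}. For $\eta\in\R^d$ and $a\in\B_r$, put $Y_u^a=\eta\cdot M_uV_a(X_u)$.

\emph{Step 1.} We show that, almost surely, the only $\eta$ satisfying
\begin{equation}\label{eq:degenerate}
\sum_{\ell=1}^m\int_0^tY_u^{e_\ell}\,dDF_u^\ell=0
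\end{equation}
is $\eta=0$. By Lemma \ref{lem:rough} and the Borel--Cantelli lemma, almost surely all sufficiently short dyadic subintervals $J$ of $[0,t]$ are rough. For each of the countably many associated intervals $J_j$, the path $\Pi_{J_j}DF$ is constant on either side of $J_j$. Projecting \eqref{eq:degenerate} and using Young's estimate, we get, for $\tau\in J$ and a finite random $C$,
\[\Big\|\sum_\ell Y_\tau^{e_\ell}\,\Pi_{J_j}DF^\ell_{J_j}\Big\|\le C|J|^{2\gamma}.\]
Definition \ref{def:rough}(c) gives $|Y_\tau^{e_\ell}|\le C|J|^{2\gamma-\theta}$, so $Y^{e_\ell}\equiv0$ for $\ell\ge1$. Next, for $a\in\B_{r-1}$, the chain rule gives
\[dY_u^a=Y_u^{[e_0,a]}\,du+\sum_{\ell=1}^mY_u^{[e_\ell,a]}\,dF_u^\ell.\]
Suppose that $Y^a\equiv0$. Integrating over $J_j$ and using Definition \ref{def:rough}(b), we find in the same way that $Y^{[e_\ell,a]}\equiv0$ for $\ell\ge1$. The equation then forces $Y^{[e_0,a]}\equiv0$. By induction, $\eta\cdot M_0V_a(x_0)=0$ for all $a\in\B_r$. Since $M_0$ is invertible, $\eta=0$.

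\emph{Step 2.} Let $(h_i)$ be an orthonormal basis of $\HHH$, and put $G_k=(W(h_1),\dots,W(h_k))$. Expand $F$ in the Hermite polynomials of $G_k$. The expansion is finite, and its coefficients are processes independent of $G_k$. By orthogonality they satisfy $\mathbf{(A_1)}$, so they have $\gamma$-H\"older versions. Given these coefficients, $X_t$ is therefore a $C^1$ function of $G_k$, with partial derivatives
\[\sum_\ell\int_0^tM_uV_\ell(X_u)\,d\langle DF_u^\ell,h_i\rangle,\qquad1\le i\le k.\]
Let $\Omega_k$ be the event that these vectors span $\R^d$. The preimage of a null set $\mathcal N$ under a submersion is null, so $\P(\Omega_k\cap\{X_t\in\mathcal N\})=0$. By Step 1, $\P(\bigcup_k\Omega_k)=1$, and the result follows.
\end{proof}

\section{Application: equations driven by Hermite processes}\label{sec:hermite}

For $q\ge1$ and $H\in(1/2,1)$, put $\beta=\frac12-\frac{1-H}q\in(0,\frac12)$. The Hermite process of order $q$ and parameter $H$ is $Z_t=I_q(f_t)$, where the underlying Hilbert space is $L^2(\R)$ and
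\[f_t(x_1,\dots,x_q)=c_{H,q}\int_0^t\prod_{j=1}^q(u-x_j)_+^{\beta-1}\,du.\]
The constant $c_{H,q}>0$ is chosen so that $\E[Z_I^2]=|I|^{2H}$. The orders $q=1$ and $q=2$ give fractional Brownian motion and the Rosenblatt process.

\begin{Thm}\label{thm:hermite}
Let $F=(Z^1,\dots,Z^m)$, where the $Z^\ell$ are independent Hermite processes with arbitrary orders $q_\ell\ge1$ and parameters $H_\ell\in(1/2,1)$. For every $T$, hypotheses $\mathbf{(A_1)}$ and $\mathbf{(A_2)}$ hold with $H=\min_\ell H_\ell$ and $K=\max_\ell H_\ell$. Theorems \ref{thm:smooth}, \ref{thm:ac} and \ref{thm:finite} therefore apply. In particular, for every $t>0$, the law of $X_t$ has a smooth density on $\U$, and it is absolutely continuous on $\R^d$ if $x_0\in\U$.
\end{Thm}

\begin{proof}
Hypothesis $\mathbf{(A_1)}$ is clear, and $K<1<2H$. We first check $\mathbf{(A_2)}$ for a single process $Z$. Contracting $f_t$ with a direction $h$ inserts a fractional integral of $h$ into the time integral, a fact also used in \cite{Mol}. We choose $h$ so that this fractional integral has compact support. For $\phi\in C_c^\infty(\R)$, let
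\[h_\phi(x)=\frac{\sin\pi\beta}{\pi}\int_\R(x-y)_+^{-\beta}\phi'(y)\,dy.\]
This function is bounded and vanishes near $-\infty$. It is $O(x^{-1-\beta})$ at $+\infty$, because $\int\phi'=0$. Thus $h_\phi\in L^2(\R)$, and the Beta integral gives
\[\int_\R(u-x)_+^{\beta-1}h_\phi(x)\,dx=\int_{-\infty}^u\phi'(y)\,dy=\phi(u).\]
Since $f_J\ge0$ and $|h_\phi|$ are square integrable, Fubini's theorem yields
\begin{equation}\label{eq:contraction}
f_J\otimes_1h_\phi=c_{H,q}\int_J\phi(u)\prod_{j=1}^{q-1}(u-x_j)_+^{\beta-1}\,du,\qquad\langle f_J,h_\phi^{\otimes q}\rangle=c_{H,q}\int_J\phi^q.
\end{equation}
Let $\HHH_I$ be the closure of the space of all $h_\phi$ with $\phi$ supported in the interior of $I$. These spaces increase with $I$. If $I$ and $J$ have disjoint interiors, the first identity in \eqref{eq:contraction} shows that $\Pi_IDZ_J=0$. This is (i).

For (ii), fix a non-negative, non-zero $\phi_0\in C_c^\infty(0,1)$. For $I=[s,s+\delta]$, put $\phi(u)=\phi_0((u-s)/\delta)$. Then $h_\phi(x)=\delta^{-\beta}h_{\phi_0}((x-s)/\delta)$, so $\|h_\phi\|=\delta^{1/2-\beta}\|h_{\phi_0}\|$. By \eqref{eq:contraction}, the unit vector $e=h_\phi/\|h_\phi\|\in\HHH_I$ satisfies
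\[\langle f_I,e^{\otimes q}\rangle=c\,\delta^{1-q(1/2-\beta)}=c\,\delta^H,\qquad c>0.\]
The variable $I_q(e^{\otimes q})$ is centred, has variance $q!$, and is independent of $\G_I$. Integrating by parts $q$ times in the direction $e$, we get
\[\E[Z_I\,I_q(e^{\otimes q})\mid\G_I]=q!\,\langle f_I,e^{\otimes q}\rangle.\]
The Cauchy--Schwarz inequality now gives $\Var(Z_I\mid\G_I)\ge q!\,c^2\delta^{2H}$.

For the vector $F$, realise the components on the $m$ summands of $\HHH=L^2(\R,\R^m)$, and let $\HHH_I$ be the direct sum of the spaces just constructed. Property (i) is preserved. The components are independent conditionally on $\G_I$, so
\[\Var(y\cdot F_I\mid\G_I)\ge c\sum_\ell y_\ell^2|I|^{2H_\ell}\ge c'|y|^2|I|^{2K}.\qedhere\]
\end{proof}

We end with two features of the Gaussian theory that are lost when $q\ge2$. Both rest on the following tail bound \cite[Theorem 6.12]{Jan}: if $G\ne0$ belongs to the $q$th chaos, there is $C$ such that
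\begin{equation}\label{eq:tail}
\P(|G|\ge z)\ge\exp(-Cz^{2/q})\qquad\text{for all large }z.
\end{equation}

\begin{Prop}\label{prop:notsmooth}
Let $Z$ be a Hermite process of order $q\ge2$, and let $X$ solve $dX=\sin(X)\,dZ$ with $x_0=\pi/2$. The equation is elliptic at $x_0$, but for no $t>0$ does $X_t$ have a density in $C^\infty(\R)$. If $q\ge3$, its density belongs to no $L^p(\R)$ with $p>1$.
\end{Prop}

\begin{proof}
We have $X_t=2\arctan(e^{Z_t})\in(0,\pi)$, and the distance from $X_t$ to $\{0,\pi\}$ is at most $2e^{-|Z_t|}$. By \eqref{eq:tail}, for large $z$,
\[\P\big(\operatorname{dist}(X_t,\{0,\pi\})\le2e^{-z}\big)\ge\exp(-Cz^{2/q}).\]
A smooth density would vanish to infinite order at $0$ and $\pi$. The left-hand side would then be $O(e^{-kz})$ for every $k$, which is impossible if $q\ge2$. A density in $L^p$ would make it $O(e^{-(1-1/p)z})$, which is impossible if $q\ge3$.
\end{proof}

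\begin{Prop}\label{prop:notsobolev}
Let $F=(Z^1,Z^2)$ consist of independent Hermite processes of order $q\ge2$. There are $C_b^\infty$ vector fields on $\R^2$ and a point $x_0$ such that the solution at time $2$ is not in $\D^{1,p}$ for large $p$. If $q\ge3$, it is not in $\D^{1,p}$ for any $p>1$.
\end{Prop}

\begin{proof}
Take a non-negative, non-zero $\chi\in C_c^\infty(0,1)$, and put
\[V_0=\partial_1,\qquad V_1=\chi(x_1)\partial_2,\qquad V_2=\pm\chi(x_1-1)\sin(x_2)\partial_2.\]
Start the equation from $(0,y)$. At time $2$, the second coordinate is $\Xi=\phi_A(y+G)$, where $(\phi_a)_{a\in\R}$ is the flow of the vector field $\sin$ and
\[G=\int\chi(u)\,dZ_u^1,\qquad A=\pm\int\chi(u-1)\,dZ_u^2.\]
These are independent non-zero elements of the $q$th chaos, and $DA\perp DG$. By \eqref{eq:tail}, we can choose the sign so that $\P(A\ge z)\ge\frac12\exp(-Cz^{2/q})$ along a sequence $z\to\infty$.

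For small $c>0$, the measure $\P(\|DG\|\ge c,\ G\in\cdot\,)$ is non-zero, so it has positive lower Lebesgue density at some point. We take this point to be $-y$. For $|x|<\pi$ we have $\phi_a(x)=2\arctan(e^a\tan(x/2))$, so $\phi_a'(x)\ge e^a/2$ when $a\ge0$ and $|x|\le e^{-a}$. If $\Xi\in\D^{1,p}$, the chain rule and the locality of $D$ give $\|D\Xi\|\ge\phi_A'(y+G)\|DG\|$. Conditioning on $A$, we obtain, for some $c',z_0>0$,
\[\E\|D\Xi\|^p\ge c'\,\E\big[e^{(p-1)A}\mathbf 1_{\{A\ge z_0\}}\big].\]
The right-hand side is infinite if $q\ge3$ and $p>1$, and also if $q=2$ and $p>1+C$.
\end{proof}

\begin{Rmk}
Theorem 4.1 of \cite{LNN}, in its April 2026 version, asserts that $X_t\in(\D^{1,\infty})^d$. Proposition \ref{prop:notsobolev} shows that the integrability part of this assertion fails for $q\ge2$. Absolute continuity only requires local differentiability, as the proof of Theorem \ref{thm:finite} illustrates.
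\end{Rmk}

\appendix
\section{On the non-determinism hypothesis}\label{app}

The first two examples satisfy all the assumptions made on the noise in \cite{LNN}. In both, $m=1$, so the independence hypothesis $\mathbf{(H_4)}$ of that paper is void, and its regularity hypothesis $\mathbf{(H_2)}$ is immediate. Its non-degeneracy hypothesis $\mathbf{(H_5)}$ holds as soon as, almost surely, every function $Y$ that is H\"older of order greater than $1/2$ satisfies
\begin{equation}\label{eq:H5}
\int_0^tY_u\,dDF_u=0\quad\Longrightarrow\quad Y_t=0.
\end{equation}
Let $B$ be a fractional Brownian motion with $H>1/2$. Recall that, for bounded $Y$, the identity $\int_0^TY_u\,dDB_u=0$ forces $Y=0$ almost everywhere.

\paragraph{The assumptions of \cite{LNN} do not give smoothness.}
Let $F=GB$, where $G$ is a standard Gaussian variable in the first chaos, independent of $B$. Then $DF=B\,DG+G\,DB$ with $DG\perp DB$, so \eqref{eq:H5} holds. The process $X=F$ solves a uniformly elliptic equation. However, $X_t$ is a product of two independent centred Gaussian variables, so its density is unbounded at $0$.

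\paragraph{They do not allow a bracket condition.}
Put
\[A=\int_0^TB_u\,du=\int_0^T(T-u)\,dB_u,\qquad F_t=B_t-\frac{\E[AB_t]}{\E[A^2]}\,A.\]
If $\int_0^tY_u\,dDF_u=0$, then $Y\mathbf 1_{[0,t]}$ is almost everywhere a multiple of $u\mapsto T-u$. Hence \eqref{eq:H5} holds for every $t\le T$. The process $X_t=(F_t,\int_0^tF_u\,du)$ solves \eqref{eq:sde} with $V_1=\partial_1$ and $V_0=x_1\partial_2$, so $\U=\R^2$. But the second coordinate of $X_T$ is $0$.

\paragraph{The case $K=2H$ cannot be allowed.}
Let $1/3<H<1/2$, and let $F$ be a planar fractional Brownian motion with parameter $2H$. Start from its iterated Young integrals, add $F_I^1$ to the coordinate $21$, and subtract it from the coordinate $12$. This gives a weakly geometric lift satisfying $\mathbf{(A_1)}$ with index $H$. By the proof of Theorem \ref{thm:hermite}, conditions (i) and (ii) of $\mathbf{(A_2)}$ hold with $K=2H$. Take $V_0=0$, $V_1=e^{-x_2}\partial_1$ and $V_2=\partial_2$, which form an elliptic system. The second-order Euler expansion gives
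\[X_v^1-X_u^1=e^{-X_u^2}\big(F^1_{u,v}-\mathbf F^{21}_{u,v}\big)+o(v-u)=o(v-u).\]
Thus $X^1$ is constant, and $X_t$ has no density. The condition $K<2H$ is therefore sharp in this range of $H$. We do not claim that it is sharp when $H>1/2$.

\end{document}
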